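\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}

\title{The threshold for $k$-regular subgraphs of random graphs\\ is the $k$-core threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $k\ge4$, the random graph $\G(n,c/n)$ asymptotically almost surely contains a $k$-regular subgraph whenever $c$ exceeds the threshold for a nonempty $k$-core. This confirms a prediction of Pretti and Weigt and disproves a conjecture of Bollob\'as, Kim and Verstra\"ete. The statement is known to be false for $k=3$. For large $k$ we also show that, in the random graph process, the first $k$-regular subgraph asymptotically almost surely appears at the same step as the $k$-core.
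\end{abstract}

\section{Introduction}

The {\sl $k$-core} of a graph is its maximal subgraph with all degrees at least $k$. A $k$-regular subgraph, by which we always mean a nonempty one, must lie inside the $k$-core. This paper concerns whether a random graph has such a subgraph as soon as its $k$-core is nonempty. Fix $k\ge3$, and put
\[
p_j(x)=\frac{e^{-x}x^j}{j!},\qquad \pi(x)=\sum_{j\ge k-1}p_j(x),\qquad c_k=\min_{x>0}\frac{x}{\pi(x)}.
\]
Pittel, Spencer and Wormald~\cite{PSW} proved that the $k$-core of $\G(n,c/n)$ is a.a.s.\ empty if $c<c_k$, and a.a.s.\ has linearly many vertices if $c>c_k$. Here a.a.s.\ stands for ``with probability tending to $1$ as $n\to\infty$''.

Bollob\'as, Kim and Verstra\"ete~\cite{BKV} found $k$-regular subgraphs for $c$ above roughly $4k$. They showed that the threshold for a $3$-regular subgraph is strictly greater than $c_3$, and conjectured a similar gap for every $k\ge4$. Pretti and Weigt~\cite{PW} predicted by the cavity method that, on the contrary, there is no gap when $k\ge4$. Pra\l at, Verstra\"ete and Wormald~\cite{PVW} proved for large $k$ that the $(k+2)$-core has a $k$-regular subgraph omitting at most one vertex, so that the threshold is at most $c_{k+2}$. The same was proved of the $(k+1)$-core by Chan and Molloy~\cite{CM} for large $k$, and by Anastos~\cite{A} for all $k$. Letzter~\cite{Le} showed that the threshold is sharp, and Gao~\cite{Ga} showed for large $k$ that the first $k$-regular subgraph covers most of the $k$-core. The best previous bound for large $k$ is $c_k+e^{-k/300}$, due to Mitsche, Molloy and Pra\l at~\cite{MMP}. We determine the threshold for every $k\ge4$.

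\begin{theorem}\label{main}
If $k\ge4$ and $c>c_k$ are fixed, then $\G(n,c/n)$ a.a.s.\ contains a $k$-regular subgraph.
\end{theorem}

For large $k$ we can identify the exact moment of appearance. Let $G_0,G_1,\dots$ be the random graph process on $n$ vertices, in which edges are added one at a time uniformly at random, and let $\tau$ be the least $m$ for which $G_m$ has a nonempty $k$-core.

\begin{theorem}\label{hitting}
There is a constant $k_0$ such that for each fixed $k\ge k_0$, the $k$-core of $G_\tau$ a.a.s.\ has a $k$-regular subgraph containing all but at most $e^{-k}n$ of its vertices.
\end{theorem}

Theorems~\ref{main} and~\ref{hitting} are proved in Sections~\ref{sec:main} and~\ref{sec:hitting}. For Theorem~\ref{main} we decide which edges of the core to keep by an algorithm that always makes forced decisions first. This principle goes back to Karp and Sipser~\cite{KS} and to the unit clause rule~\cite{CF}, and Anastos~\cite{A} used it in the $(k+1)$-core. In our algorithm a vertex of degree $k$ has two options: it keeps all of its edges or none. Once these vertices have been dealt with, Tutte's factor theorem completes the subgraph. This succeeds with probability bounded away from zero, which is enough by Letzter's theorem.

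The algorithm is governed by a single differential equation. For $c>c_k$, let $\la$ be the larger positive root of $x=c\pi(x)$, and define
\[
g(x)=c\,p_{k-1}(x),\qquad \psi(u,v)=1-(k-1)\Bigl(1-\frac1{v-u}\int_u^v g(x)\,dx\Bigr).
\]

\begin{lemma}\label{ode}
Let $k\ge4$, and let $c>c_k$ be sufficiently close to $c_k$. There is $u^*>0$ such that the solution $v=\bar v(u)$ of
\begin{equation}\label{eq:ode}
\frac{dv}{du}=-\frac{g(u)}{\psi(u,v)},\qquad v(0)=\la,
\end{equation}
exists on $[0,u^*]$ and satisfies $v>u$ and $\psi(u,v)>\sqrt{g(u)g(v)}$ there. Moreover $\psi(u,v)<1$ for $u<u^*$, and $\psi(u,v)=1$ for $u=u^*$.
\end{lemma}

The inequality $\psi>\sqrt{g(u)g(v)}$ says that the forced decisions form a subcritical branching process, and $\psi=1$ says that the vertices of degree $k$ have run out. Lemma~\ref{ode}, which is proved in Section~\ref{sec:ode}, is the only place where $k\ge4$ is essential.

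Our value of $k_0$ is very large. We expect the first $k$-regular subgraph to appear a.a.s.\ at time $\tau$ for every $k\ge4$, but we have not proved this for $4\le k<k_0$. The value of the threshold for $k=3$ also remains open.

We write $d(x)$ for the degree of a vertex, $d_S(x)$ for its number of neighbours in $S$, $e(S)$ for the number of edges inside $S$, and $e(S,T)$ for the number of edges between disjoint sets $S$ and $T$. For a function $f$ on vertices, $f(S)=\sum_{x\in S}f(x)$. Logarithms are natural.

\section{Factors of Graphs}

Let $J$ be a simple graph in which each vertex $x$ carries positive integers $a(x)$ and $b(x)$ with $a(x)+b(x)=d(x)$. An {\it $a$-factor} is a spanning subgraph in which each $x$ has degree $a(x)$. Given disjoint $S,T\subseteq V(J)$, call a component $Q$ of $J-S-T$ {\it odd} if $a(Q)+e(Q,T)$ is odd. Let $q(S,T)$ be the number of odd components, and put
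\[
\delta(S,T)=a(S)+b(T)-e(S,T)-q(S,T).
\]
The pair $(S,T)$ is a {\it barrier} if $\delta(S,T)<0$.

\begin{theorem}[Tutte~\cite{T}]
The graph $J$ has an $a$-factor if and only if it has no barrier. Furthermore, $\delta(S,T)\equiv a(V(J))\pmod2$ for all $S$ and $T$.
\end{theorem}

Call a path {\it alternating} if it has a proper $2$-colouring with $a=1$ on one colour class and $b=1$ on the other. An {\it obstruction} is a connected subgraph $H$, with minimum degree at least $2$ and more edges than vertices, in which every path formed by vertices of degree $2$ in $H$ is alternating. The next lemma uses the standard device of taking a minimal barrier.

\begin{lemma}\label{barrier}
Suppose that $a(V(J))$ is even and that $(S,T)$ is a barrier with $|S|+|T|$ minimum. Let $X$ be the set of vertices of $J-S-T$ outside one largest component, and let $Z=S\cup T\cup X$.
\begin{itemize}
\item[\rm(i)] $Z\ne\emptyset$. Also $d_{T\cup X}(x)>a(x)$ for $x\in S$, and $d_{S\cup X}(x)>b(x)$ for $x\in T$.
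\item[\rm(ii)] If $J$ is connected, then $J[Z]$ contains an obstruction.
\item[\rm(iii)] The components of $J-S-T$ can be divided into two groups, each with at least $|X|/2$ vertices in total.
\item[\rm(iv)] There is a barrier $(S',T')$ with $S\subseteq S'$ and $T\subseteq T'$ such that every component of $J-S'-T'$ contains a cycle.
\end{itemize}
\end{lemma}

\begin{proof}
By parity, $\delta(S,T)\le-2$. If $Z=\emptyset$, then $J$ is connected and $\delta(S,T)=0$, which is impossible. Let $h(x)$ be the number of odd components inside $X$ adjacent to $x$. Removing a vertex $x$ from $S$ increases $\delta$ by at most $d_T(x)-a(x)+h(x)+1$, and by minimality the increase is at least $2$. The same argument applies to $T$, so
\begin{equation}\label{eq:min}
d_T(x)+h(x)>a(x)\quad(x\in S),\qquad d_S(x)+h(x)>b(x)\quad(x\in T).
\end{equation}
This gives (i).

Vertices of $X$ have all their neighbours in $Z$, so $J[Z]$ has minimum degree at least $2$. Consider its vertices of degree $2$. Those in $X$ have $a=b=1$. By~\eqref{eq:min}, those in $S$ have $a=1$, and their neighbours in $Z$ lie in $T$ or in odd components. The symmetric statement holds for $T$. On a path of such vertices, take two successive members of $S\cup T$, separated by $r$ vertices of $X$. If $r=0$, one is in $S$ and the other is in $T$. If $r>0$, the $r$ vertices form an odd component $Q$, so $r+e(Q,T)$ is odd. In either case the two members are at even distance exactly when both are in $S$ or both are in $T$. Hence the path is alternating.

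For (ii) it remains to exclude the possibility that $J[Z]$ is a union of cycles. In that event $a(S)+b(T)=|S|+|T|$. As $J$ is connected, every cycle meets $S\cup T$, which therefore cuts the cycles into $|S|+|T|$ arcs. Each $S$--$T$ edge and each component inside $X$ accounts for one arc. Thus $\delta(S,T)\ge-1$, a contradiction.

For (iii), add the components one at a time to the smaller group. The sizes of the groups never differ by more than the order of a largest component.

For (iv), suppose that some $x\notin S\cup T$ has at most one neighbour outside $S\cup T$. Adding $x$ to $S$ or to $T$ changes $a(S)+b(T)-e(S,T)$ by $a(x)-d_T(x)$ or by $b(x)-d_S(x)$ respectively. These integers sum to at most $1$, so one of them is not positive. With that choice, $q$ falls by at most $1$, and by parity $\delta$ does not increase. Repeat until no such $x$ exists.
\end{proof}

\section{Structure of the $k$-core}\label{sec:core}

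The function
\[
R(x)=\frac{\pi(x)}{p_{k-1}(x)}=\sum_{i\ge0}\frac{x^i}{k(k+1)\cdots(k+i-1)}
\]
has positive derivative, and the derivative of $x/\pi(x)$ is $p_{k-1}(x)(R(x)-k+1)/\pi(x)^2$. So the minimum $c_k$ is attained only at the point $\la_k$ with $R(\la_k)=k-1$, and the second derivative is positive there. For $c>c_k$ we have $\la>\la_k$, and $\la\to\la_k$ as $c\to c_k$.

Let $K$ be the $k$-core of $\G(n,c/n)$, where $c>c_k$. For each fixed $j\ge k$, it a.a.s.\ has $p_j(\la)n+o(n)$ vertices of degree $j$; see~\cite{CW,JL1}. By Markov's inequality, with probability at least $1/2$ it satisfies
\begin{equation}\label{eq:tail}
\sum_z 2^{d(z)}\le Cn
\end{equation}
with $C=2e^c$. Given its degree sequence, $K$ is uniformly distributed. It can therefore be generated by giving each vertex $z$ a set of $d(z)$ {\it points}, pairing all the points uniformly at random, and conditioning on the resulting multigraph being simple.

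We work with pairings in which each vertex either is {\it low}, with $k$ points, or has a {\it type} $(a,b)$, with $a+b$ points, where $1\le a\le k$ and $b\ge1$. In $K$, the vertices of degree $k$ are low and a vertex of degree $d>k$ has type $(k,d-k)$. A labelling of the points by ``in'' and ``out'' is {\it valid} if each vertex of type $(a,b)$ has exactly $a$ in-points and each low vertex has all its labels equal. A {\it conflict} is a pair whose two labels differ. In a valid labelling of $K$ without conflicts, the pairs of in-points form a $k$-regular subgraph.

The following process reveals the pairing while building a valid labelling. A point is {\it remaining} until its partner is revealed, and $N$ denotes the number of remaining points. A remaining point with a label is {\it pending}. A vertex is {\it open} if it has an unlabelled point. Whenever we label a point of an open vertex $z$, we update $z$ as follows. If $z$ is low, its other points get the same label. If $z$ has type $(a,b)$, its type becomes $(a-1,b)$ for the label ``in'' and $(a,b-1)$ for ``out''. If a coordinate thereby becomes zero, the unlabelled points of $z$ all get the opposite label.

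In a {\it step}, we take the oldest pending point and {\it draw} its partner uniformly from the other remaining points. If the partner is unlabelled, it gets the label of the first point. We speak of an in-step or an out-step according to that label. When nothing is pending we make a {\it free move}, of one of two kinds:
\begin{itemize}
\item[(A)] choose an open low vertex and give all its points the same label;
\item[(B)] choose a label by tossing a fair coin, draw a remaining point uniformly, and give it that label.
\end{itemize}
A {\it round} consists of a free move followed by steps until nothing is pending. The round {\it touches} the vertex of the free move and the vertices of the points drawn. A {\it collision} is a draw from a vertex already touched in the round. Conflicts can arise only at collisions.

To follow the process we give the points random positions, an idea taken from the analyses of the $k$-core by Kim~\cite{K} and by Janson and Luczak~\cite{JL1}. Here the positions are consumed from both ends. Place the points independently and uniformly in an interval $(u_0,v_0)$. Carry out a draw for the label ``in'' by taking the leftmost eligible point, and a draw for ``out'' by taking the rightmost. Let $u$ and $v$ be the positions of the latest draws of these two kinds, starting from $u_0$ and $v_0$, and put $w=v-u$. Given the history, the eligible points are independent and uniform in $(u,v)$, so each draw is indeed uniform. Let $n_{a,b}$ be the number of open vertices whose current type is $(a,b)$, and put
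\[
\rho_{a,b}(u,v)=p_{k-a}(u)\,p_{a+b}(v-u).
\]
Note that initially, in $K$, we have $n_{a,b}/n\to\rho_{a,b}(0,\la)$.

\begin{lemma}\label{counts}
Suppose that~\eqref{eq:tail} holds and that initially $n_{a,b}/n\to\rho_{a,b}(u_0,v_0)$ for every type. Then a.a.s., uniformly throughout the process, $n_{a,b}=n\rho_{a,b}(u,v)+o(n)$ for each fixed type, and
\begin{gather*}
\sum_{a,b}(a+b)n_{a,b}=nw\int_u^vp_{k-1}(x)\,dx+o(n),\\
\sum_b b(b+1)n_{1,b}=nw^2p_{k-1}(u)+o(n),\qquad \sum_a a(a+1)n_{a,1}=nw^2p_{k-1}(v)+o(n).
\end{gather*}
\end{lemma}

\begin{proof}
A vertex of initial type $(a_0,b_0)$ is open with type $(a,b)$ exactly when it has $a_0-a$ points in $(u_0,u]$ and $b_0-b$ points in $[v,v_0)$. So $n_{a,b}$ is determined by $(u,v)$ and the positions. For fixed $(u,v)$ it is a sum of independent indicators.

To find its mean, consider a Poisson process of rate $1$ on $[0,v_0]$. It has $k-a_0$ points in $[0,u_0]$ and $a_0+b_0$ points in $(u_0,v_0)$ with probability $\rho_{a_0,b_0}(u_0,v_0)$, and the latter points are then independent and uniform. Summing over $(a_0,b_0)$, we see that the mean of $n_{a,b}/n$ tends to the probability of $k-a$ points in $[0,u]$ and $a+b$ points in $(u,v)$. This is $\rho_{a,b}(u,v)$. Chebyshev's inequality gives the estimate for all $(u,v)$ in a fixed grid of mesh $\eps$. A.a.s.\ each cell contains $O(\eps n)$ points, so the estimate is uniform.

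By~\eqref{eq:tail}, we may replace $n_{a,b}$ by $n\rho_{a,b}$ in the three sums with error $o(n)$. Let $U$ and $W$ be independent Poisson variables with means $u$ and $w$. Using $jp_j(w)=wp_{j-1}(w)$, the sums become $nw\,\pr(U<k\le U+W)$, $nw^2\,\pr(U=k-1)$ and $nw^2\,\pr(U+W=k-1)$, as claimed.
\end{proof}

When using such estimates, we bound their errors by a fixed sequence tending to zero and halt the analysis if one of them is violated. This has probability $o(1)$.

At the start of a round, let $n_{\rm low}$ be the number of open low vertices, and put
\[
m_0=\frac{k(k-1)n_{\rm low}}N,\qquad m_1=\frac1N\sum_b b(b+1)n_{1,b},\qquad m_2=\frac1N\sum_a a(a+1)n_{a,1}.
\]
Let $L$ be the sum of the initial degrees of the vertices touched in the round, counted with multiplicity. Let $s_\tin$ and $s_\tout$ be its numbers of in-steps and out-steps, so that $s_\tin+s_\tout\le L$.

\begin{lemma}\label{round}
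Fix $\eta>0$ and assume~\eqref{eq:tail}. Suppose that a round starts with $N\ge\eta n$ and $m_0+\sqrt{m_1m_2}\le1-\eta$. Then the following hold conditionally on the history, with constants depending only on $k$, $C$ and $\eta$.
\begin{itemize}
\item[\rm(i)] $\ex L^2=O(1)$ and $\pr(L>\log^2n)=n^{-\omega(1)}$.
\item[\rm(ii)] A collision occurs with probability $O(1/n)$.
\item[\rm(iii)] If the free move labels a low vertex ``in'', then $(1-m_0)\,\ex s_\tout=m_1\ex s_\tin+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L_t$ be the contribution to $L$ after $t$ steps, and stop when the round ends or $L_t>\log^2n$. Until then, up to errors $o(1)$, an in-step creates on average $m_0$ pending in-points and $m_1$ pending out-points. An out-step creates on average $m_0$ pending out-points and $m_2$ pending in-points. Each step also uses up one pending point, and a second one with probability $o(1)$.

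By hypothesis, the equations
\[
(1-m_0)\omega_\tin-m_1\omega_\tout=1,\qquad (1-m_0)\omega_\tout-m_2\omega_\tin=1
\]
have a bounded positive solution. Give the pending points weights $\omega_\tin$ and $\omega_\tout$ according to their labels, and let $Y_t$ be the total weight. Each step changes $Y_t$ by $-1+o(1)$ in expectation. The changes in $Y_t$ and $L_t$ are at most a constant times the degree of the vertex drawn, which has a bounded exponential moment by~\eqref{eq:tail}. So for a small constant $\kappa>0$ the drift of $Y_t+\kappa L_t$ is at most $-1/2$, and for a small constant $\theta>0$ the stopped process $\exp(\theta(Y_t+\kappa L_t))$ is a supermartingale. Its initial mean is $O(1)$. Hence $\pr(L>x)=O(e^{-\theta\kappa x})$ for $x\le\log^2n$. Since $L$ is always at most polynomial in $n$, this gives (i).

A step is a collision with conditional probability $O(L_t/n)$, so (ii) follows from $\ex L^2=O(1)$. For (iii), apply optional stopping to the number of pending out-points, which is zero both after the free move and at the end of the round.
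\end{proof}

\section{Factors of the residual graph}

We now study the graph that will be left when the low vertices are gone. Fix $0<u_0<v_0$. Throughout this section, $J$ is the multigraph of a random pairing which has no low vertices, satisfies~\eqref{eq:tail}, and has $n_{a,b}/n\to\rho_{a,b}(u_0,v_0)$ for every type. Let $N_0$ be its number of points. Then $J$ has minimum degree at least $2$, and $\Omega(n)$ of its vertices have degree at least $3$. By~\eqref{eq:tail}, a set of $\eps n$ vertices holds at most $\eps'n$ points, where $\eps'\to0$ as $\eps\to0$.

Run the process on $J$ with free moves of kind (B). At the start of a round $m_0=0$ and $N=\sum(a+b)n_{a,b}$. So by Lemma~\ref{counts}, for any fixed $\gamma>0$ and while $w\ge\gamma$,
\begin{equation}\label{eq:sub}
N=nw^2\bar p+o(n),\qquad \sqrt{m_1m_2}=\frac{\sqrt{p_{k-1}(u)p_{k-1}(v)}}{\bar p}+o(1)\le1-\eta .
\end{equation}
Here $\bar p\le1$ is the mean of $p_{k-1}$ on $[u,v]$, and $\eta=\eta(\gamma)>0$. The inequality follows from Jensen's inequality, the strict concavity of $\log p_{k-1}$, and compactness.

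\begin{lemma}\label{flexible}
For every $\eps>0$ there is $\beta>0$ such that $J$ a.a.s.\ has the following property. Given any set $B$ of at least $\eps n$ points and any labelling $\chi$ of $B$, some valid labelling of $J$ agrees with $\chi$ on at least $2\beta n$ points and has at most $\beta n$ conflicts.
\end{lemma}

\begin{proof}
We may assume $\eps n\le N_0$. Run the process until no point remains. By~\eqref{eq:sub} and Lemma~\ref{round}, the rounds starting with $w\ge\gamma$ a.a.s.\ produce $o(n)$ conflicts. After them at most $\gamma^2n+o(n)$ points remain. As $\gamma$ is arbitrary, there are a.a.s.\ $o(n)$ conflicts in all.

While $N\ge N_0/2$, the value of $w$ is bounded away from zero, so the number of points used in a round has bounded conditional second moment. Hence, for a small constant $\alpha>0$, the first $\alpha n$ rounds a.a.s.\ use at most $\eps n/2$ points. Choose a constant $r>0$ with $r\le\eps n/4N_0$, and put $\beta=\alpha r/4$. Let $\mathcal E$ be the event that these rounds use at most $\eps n/2$ points and that there are at most $\beta n$ conflicts in all. Since $\pr(\mathcal E)\to1$, a.a.s.\ $J$ satisfies $\pr(\mathcal E\mid J)\ge1/2$.

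Fix such a $J$, together with $B$ and $\chi$. Given $J$, the free moves still use uniform draws and fair coins. While at most $\eps n/2$ points have been used, each free move labels a point of $B$ in agreement with $\chi$ with conditional probability at least $r$. So the probability that $\mathcal E$ holds with fewer than $\alpha rn/2$ agreements is $o(1)$, uniformly in $J$, $B$ and $\chi$. Some outcome therefore has both required properties.
\end{proof}

\begin{lemma}\label{small}
For some $\eps>0$, a.a.s.\ $J$ has no obstruction with at most $\eps n$ vertices.
\end{lemma}

\begin{proof}
Such an obstruction uses at most $\eps'n$ points. Suppose that it has $r$ more edges than vertices, so $1\le r\le\eps'n$, and that $t$ of its vertices have degree at least $3$ in it. Then $t\le2r$, and these $t$ vertices are joined by $t+r$ paths or cycles whose interiors are alternating.

By~\eqref{eq:tail} there are at most $(Cn)^t/t!$ choices for the $t$ vertices and the points used at them. There are at most $(6r)^{t+r}$ ways to match up these points as the ends of the paths. An interior vertex with an ordered pair of its points can be chosen in $m_1N_0$ ways if $a=1$, and in $m_2N_0$ ways if $b=1$, where $m_1$ and $m_2$ take their initial values. Each required pair is present with conditional probability at most $1/(N_0-\eps'n)$. By~\eqref{eq:sub}, if $\eps$ is small then summing over the length of one path gives a convergent geometric series, with total $O(1/n)$. Thus, for constants $C_1$ and $C_2$ that stay bounded as $\eps\to0$, the expected number of obstructions is at most
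\[
\sum_{1\le r\le\eps'n}\ \sum_{t\ge1}\frac{(Cn)^t}{t!}\Bigl(\frac{C_1r}{n}\Bigr)^{t+r}\le\sum_{1\le r\le\eps'n}\Bigl(\frac{C_2r}{n}\Bigr)^r.
\]
This is $o(1)$ when $\eps$ is small.
\end{proof}

\begin{lemma}\label{cuts}
For every $\eps>0$ there is $\gamma>0$ such that the following holds a.a.s. Let $V(J)$ be partitioned into $V_1,V_2,V_3$, each holding at most $(1-\eps)N_0$ points, and let $\iota$ be the identity or a transposition of $\{1,2,3\}$. Then at least $\gamma n$ edges do not join any $V_i$ to $V_{\iota(i)}$.
\end{lemma}

\begin{proof}
Let $V_i$ hold $N_i=x_iN_0$ points. Suppose that the exceptional edges use $s\le2\gamma n$ points, leaving $N_i'$ points in $V_i$. Once these $s$ points are chosen, the number of possible pairings is at most
\[
(s!\,N_1'!\,N_2'!\,N_3'!)^{1/2}\le(3^sN_1!\,N_2!\,N_3!)^{1/2}.
\]
There are at least $(N_0!/N_0)^{1/2}$ pairings altogether. By Stirling's formula, the partition therefore violates the lemma with probability at most $e^{hn+o(n)}\prod_ix_i^{N_i/2}$, where $h\to0$ as $\gamma\to0$. The sum of $\prod_ix_i^{N_i/2}$ over all partitions with the given $N_1,N_2,N_3$ is at most
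\[
\prod_{z}\bigl(x_1^{d(z)/2}+x_2^{d(z)/2}+x_3^{d(z)/2}\bigr).
\]
Every factor is at most $1$, and the $\Omega(n)$ factors with $d(z)\ge3$ are at most $\sqrt{1-\eps}$. There are only $O(n^2)$ choices of $N_1,N_2,N_3$, so a small enough $\gamma$ will do.
\end{proof}

\begin{lemma}\label{residual}
If $a(V(J))$ is even, then for large $n$ the probability that $J$ is simple and has an $a$-factor is at least a positive constant depending only on $k$, $u_0$ and $v_0$.
\end{lemma}

\begin{proof}
Suppose that a random pairing has minimum degree at least $2$, that its degree distribution converges together with its first two moments, and that the limit is not concentrated on $2$. Then the probability that it is simple and connected tends to a positive limit determined by the limiting distribution; see Federico and van der Hofstad~\cite[Section 2]{FH}. This applies to $J$. Also, $J$ a.a.s.\ has only $o(n)$ vertex-disjoint cycles, since the expected number of cycles of each fixed length is bounded. So it suffices to find an $a$-factor when $J$ is simple and connected, has $o(n)$ disjoint cycles, and has the properties in Lemmas~\ref{flexible}--\ref{cuts}.

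Suppose there is none, and take $S,T,X$ as in Lemma~\ref{barrier}. By part (ii) of that lemma and Lemma~\ref{small}, $|S|+|T|+|X|>\eps n$. We claim that $|S|+|T|\ge\eps_1n$ for a suitably small constant $\eps_1>0$. If not, part (iii) divides $J-S-T$ into sets $V_1$ and $V_2$ of size at least $\eps n/4$ with no edges between them. With $V_3=S\cup T$ and $\iota$ the identity, every exceptional edge meets $S\cup T$. This contradicts Lemma~\ref{cuts} when $\eps_1$ is small.

Now take $(S',T')$ from part (iv), so that $q(S',T')=o(n)$. Let $B$ be the set of points of $S'\cup T'$ which do not belong to $S'$--$T'$ edges. Each of $S'$ and $T'$ holds at most $N_0/2+|B|$ points, and the other vertices hold at most $N_0-2\eps_1n$. Applying Lemma~\ref{cuts} with $\iota$ interchanging $S'$ and $T'$, we get $|B|\ge\eps_2n$ for a constant $\eps_2>0$.

Let $\chi$ be ``in'' on $S'$ and ``out'' on $T'$, and take the labelling given by Lemma~\ref{flexible}. The in-points of $S'$ and the out-points of $T'$ number $a(S')+b(T')$ in total. They include $2\beta n$ points of $B$, and one point of each $S'$--$T'$ edge that is not a conflict. Hence $a(S')+b(T')\ge e(S',T')+\beta n$. This gives $\delta(S',T')>0$, a contradiction.
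\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

Letzter~\cite{Le} proved that for $k\ge3$ there is $p^*=p^*(n)$ such that, for every $\eps>0$, the graph $\G(n,p)$ a.a.s.\ has a $k$-regular subgraph if $p>(1+\eps)p^*$, and a.a.s.\ has none if $p<(1-\eps)p^*$. It is therefore enough to show, for each $c>c_k$ sufficiently close to $c_k$, that $\G(n,c/n)$ has a $k$-regular subgraph with probability bounded away from zero. Fix a degree sequence for the core with the properties stated at the start of Section~\ref{sec:core}. We show that, with probability bounded away from zero, the random pairing is simple and has a valid labelling without conflicts.

Set aside one low vertex $z_0$, and run the process from $(u_0,v_0)=(0,\la)$ with free moves of kind (A). While there is an open low vertex other than $z_0$, label one such vertex ``in''. If only $z_0$ is left, play one last round from $z_0$. Choose its label so that the number of vertices of the core, excluding low vertices labelled ``out'', is even. This is possible because no other low vertex is labelled in that round.

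We first follow the trajectory of $(u,v)$, in the manner of the differential equation method~\cite{W}. Put $v^*=\bar v(u^*)$. Differentiating $\psi$ along the solution of~\eqref{eq:ode} at $u^*$ gives
\[
\frac{d\psi}{du}=\frac{(k-1)(1-g(u^*)g(v^*))}{v^*-u^*}>0.
\]
So for small $\eta>0$ the solution extends to $[0,u^*+\eta]$, with $\psi>1$ on $(u^*,u^*+\eta]$. By Lemma~\ref{ode} we can choose $\eta,\eta'>0$ so that $w\ge\eta$ and $\psi-\sqrt{g(u)g(v)}\ge\eta$ throughout
\[
\mathcal D=\{(u,v):0\le u\le u^*+\eta,\ |v-\bar v(u)|\le\eta'\}.
\]
We halt the process if a round ends outside $\mathcal D$.

Each step reduces $N$ by $2$. It also reduces $\log w$ by $E/(N-1)$, where $E$ is an exponential variable of mean $1$ independent of the past. Initially $N/n\to\la\pi(\la)=\la^2/c$. By Kolmogorov's inequality, a.a.s.
\begin{equation}\label{eq:N}
N=nw^2/c+o(n)
\end{equation}
for as long as $N/n$ exceeds any fixed positive constant. This covers the time spent in $\mathcal D$. Between rounds, $kn_{\rm low}=N-\sum(a+b)n_{a,b}$. So Lemma~\ref{counts} and~\eqref{eq:N} give
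\begin{equation}\label{eq:m}
m_0=1-\psi(u,v)+o(1),\qquad m_1=g(u)+o(1),\qquad m_2=g(v)+o(1).
\end{equation}
Thus Lemma~\ref{round} applies to every round played.

An in-step increases $u$ by $w/N$ in expectation, and an out-step decreases $v$ by the same amount. So the changes $\Delta u$ and $\Delta v$ in one round satisfy
\[
\ex\Delta u=\frac wN\bigl(\ex s_\tin+o(1)\bigr),\qquad \ex\Delta v=-\frac wN\bigl(\ex s_\tout+o(1)\bigr),
\]
and have second moments $O(n^{-2}\log^4n)$. By Lemma~\ref{round}(iii) and~\eqref{eq:m}, in every round except possibly the last,
\[
\ex\Bigl(\Delta v+\frac{g(u)}{\psi(u,v)}\,\Delta u\Bigr)=o(1/n).
\]
There are at most $n$ rounds. By Doob's inequality, a.a.s.\ all partial sums of $\Delta v+(g(u)/\psi(u,v))\Delta u$ are $o(1)$, as are all the increments $\Delta u$ and $\Delta v$. The function $g(u)/\psi(u,v)$ is Lipschitz near the solution curve, so Gronwall's inequality gives $v=\bar v(u)+o(1)$ throughout. Since $m_0\ge0$, we also have $u\le u^*+o(1)$ by~\eqref{eq:m}. Hence the process is a.a.s.\ not halted. It ends with $m_0=0$, and so with $(u,v)=(u^*,v^*)+o(1)$.

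Say that a round {\it fails} if it has a collision, or if it draws a point of $z_0$. By Lemma~\ref{round}, each round fails with conditional probability at most $C_3/n$, for a constant $C_3$. So with probability at least $(1-C_3/n)^n-o(1)$, the process ends as just described and no round fails. Suppose that this happens.

There are then no conflicts among the revealed edges. Each revealed edge has an end all of whose edges are revealed by the end of the same round. Consequently a loop or multiple edge involving a revealed edge would have caused a collision. The remaining points form a uniformly random pairing $J$ on the open vertices. By Lemma~\ref{counts}, it satisfies the assumptions of the previous section with $(u_0,v_0)=(u^*,v^*)$. By the choice of label for $z_0$, any valid completion of the labelling has an even number of in-points. The revealed in-points come in pairs, so $a(V(J))$ is even.

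By Lemma~\ref{residual}, with conditional probability bounded away from zero, $J$ is simple and has an $a$-factor. In that event the whole pairing is simple, and the $a$-factor together with the revealed pairs of in-points is a $k$-regular subgraph. \qed

\section{Proof of Theorem~\ref{hitting}}\label{sec:hitting}

As in~\cite{MMP}, we delete a small part of the core and apply Tutte's theorem to the rest. The difference is that our deletions are chosen so that they never force further deletions.

In this section $k$ is large, $c=c_k$, $\la=\la_k$ and $\xi=\sqrt{k\log k}$. By~\cite[Lemma 1 and its proof]{PVW}, both $c$ and $\la$ equal $k+(1+o_k(1))\xi$. Janson and Luczak~\cite{JL2} proved that $(\tau-cn/2)/\sqrt n$ converges in distribution. So a.a.s.\ $\tau$ lies in $I=\{m:|m-cn/2|\le n^{2/3}\}$. Put $\eta=10^{-6}$.

\begin{lemma}\label{edges}
A.a.s.\ $G_\tau$ has the following properties.
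\begin{itemize}
\item[\rm(i)] For all disjoint $S$ and $T$, the numbers $e(S,T)$ and $e(S)$ are within $4\sqrt k\,n$ of $c|S||T|/n$ and $c|S|^2/2n$ respectively.
\item[\rm(ii)] There are no disjoint sets $U\neq\emptyset$ and $T$ with $|U|+|T|\le\eta n$ such that $d_{U\cup T}(x)\ge k/2$ for all $x\in U$ and $d_U(x)\ge2$ for all $x\in T$.
\end{itemize}
\end{lemma}

\begin{proof}
At time $\min I$, each count in (i) is hypergeometric with mean at most $kn$. By Chernoff's inequality~\cite[Theorem 2.10]{JLR}, it deviates by $3\sqrt k\,n$ with probability at most $2e^{-2n}$. There are $3^n$ pairs $(S,T)$, and a.a.s.\ only $o(n)$ further edges arrive by time $\tau$.

It suffices to prove (ii) for $G_{kn}$. Put $s=|U|+|T|$. Of the at most $|U|s$ possible edges inside $U\cup T$ that meet $U$, at least $\max\{k|U|/4,2|T|\}\ge3s/2$ must be present. This has probability at most $(22s/n)^{3s/2}$, and $\sum_{s\le\eta n}(2en/s)^s(22s/n)^{3s/2}=o(1)$.
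\end{proof}

Let $K$ be the core, and call its vertices of degree greater than $k$ {\it high}. A {\it cluster} is a component of the subgraph induced by the low vertices. For a high vertex $z$, list with repetition the orders of the clusters reached by its edges. Let $\sigma(z)$ be the $1000$th largest entry, or $1$ if the list is shorter than that. A cluster is {\it light} if it is adjacent to some high $z$ and has order at most $\sigma(z)$. Form a loopless multigraph $F$ from $K$ by contracting each light cluster to a node and deleting the other clusters. Each high vertex loses at most $999$ edges in passing to $F$. For $X\subseteq V(F)$, let $D(X)$ be the total degree in $K$ of the vertices represented by $X$.

\begin{lemma}\label{clusters}
A.a.s.\ the core of $G_\tau$ has $np_j(\la)+O(n^{6/7})$ vertices of each degree $j\ge k$, and the following hold.
\begin{itemize}
\item[\rm(a)] At most $e^{-2k}n$ high vertices have $k/4$ or more low neighbours.
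\item[\rm(b)] There are at least $n/4k$ clusters of order $1$.
\item[\rm(c)] $D(X)\le k^2n(|X|/n)^{0.98}$ for all $X\subseteq V(F)$.
\item[\rm(d)] Every $X\subseteq V(F)$ with $|X|\le e^{-k}n$ spans fewer than $1.1|X|+4$ edges of $F$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{edges}(ii) with $T=\emptyset$, the core of $G_\tau$ a.a.s.\ has more than $\eta n$ vertices. Since $|I|=o(n)$, it suffices to show for each $m\in I$ that, with probability $1-O(1/n)$, the core of $G_m$ has either at most $\eta n$ vertices or all the stated properties. We may replace $G_m$ by the multigraph in which $2m$ points are assigned independently to random vertices and are paired at random. This is simple with probability bounded away from zero, and is then distributed as $G_m$.

We find the degree sequence as in~\cite{JL1}. Put $c'=2m/n$ and give the points uniform positions in $(0,c')$. While some vertex has a positive number, less than $k$, of remaining points, pair one of them with the rightmost other remaining point. Let $v$ be the position of the last point drawn, initially $c'$. At the end, the remaining points form the core and are paired uniformly. They are the points in $(0,v)$ belonging to vertices with at least $k$ points there.

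The following estimates hold with probability $1-n^{-\omega(1)}$. All degrees are at most $\log n$. Uniformly in $j$ and $x$, the number of vertices with at least $j$ points in $(0,x)$ is $n\sum_{i\ge j}p_i(x)+O(n^{2/3})$, by the bounded differences inequality and monotonicity in $x$. While $N\ge\eta n$ we have $N=nv^2/c'+O(n^{2/3})$, by the argument for~\eqref{eq:N} with Bernstein's inequality. So if the core has more than $\eta n$ vertices, then at the end $v$ is bounded away from zero and
\[
v^2/c=v\pi(v)+O(n^{-1/3}\log^2n).
\]
As the minimum of $x/\pi(x)$ is nondegenerate, $v=\la+O(n^{-1/7})$. This gives the stated degree sequence, which we now fix. Since $R(\la)=k-1$, the fraction of points at low vertices is $1/(k-1)+O(n^{-1/8})$. The number $n_k$ of low vertices is $(1+o_k(1))n/k$.

Let $V_s$ count the vertices in clusters of order at least $s$, where $s\le s_0=\lceil n^{1/200}\rceil$. Exploring a cluster up to order $s$ reveals at most $ks$ pairs. Outside an event of probability $O(sn^{-1/8})=o(s^{-1/2})$, the number of vertices found is dominated by the combined size of two independent branching processes with offspring distribution ${\rm Bin}(k-1,1/(k-1))$. By the Otter--Dwass formula, each has size $j$ with probability
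\[
j^{-1}\,\pr\bigl({\rm Bin}((k-1)j,1/(k-1))=j-1\bigr)=O(j^{-3/2}),
\]
uniformly in $k$. Switching two pairs changes $V_s$ by at most $8s$. So by Azuma's inequality, with probability $1-n^{-\omega(1)}$, each $V_s$ is within $n^{3/4}$ of its mean. Then $V_s\le C_0n_ks^{-1/2}$ for all $s\le s_0$, with an absolute constant $C_0$. Also (b) holds, since $\ex(n_k-V_2)\sim n_k(1-1/(k-1))^k$.

Condition on the pairs joining two points of low vertices, subject to these bounds. The other points of low vertices are then matched uniformly into the $N_H$ points of high vertices. Take a set of at most $qN_H$ of them, fix $j$, and let $Y$ count the high vertices with at least $j$ points matched to this set. Put $\mu=2n(\la q)^j/j!$. Then $\mu\ge q^j\sum_z\binom{d(z)}j$, and so $\ex\binom Yy\le\mu^y/y!$ for all $y$. Consequently
\[
\pr(Y\ge1)\le\mu,\qquad \pr(Y\ge e^2\mu+\log^2n)\le e^{-\log^2n}.
\]
For the set of all these points we can take $\la q=2$, and $j=\lceil k/4\rceil$ gives (a). For the points in clusters of order at least $s$ we can take $\la q=2C_0s^{-1/2}$ and $j=1000$. We find that, with probability $1-O(n^{-3/2})$, every $\sigma(z)$ is less than $s_0$, and for each $s$ at most $O(ns^{-500})+\log^2n$ vertices have $\sigma(z)\ge s$. Hence $\sum_z\sigma(z)^{100}=O(n)$, with an absolute implied constant. By the Cauchy--Schwarz inequality,
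\[
\sum_{x\in V(F)}D(\{x\})^{50}\le\sum_{z\ \rm high}\bigl(d(z)^{50}+d(z)(k\sigma(z))^{50}\bigr)\le k^{52}n.
\]
Now (c) follows from H\"older's inequality.

For (d), keep the same conditioning. Consider any set $X$ of $x\le e^{-k}n$ high vertices and clusters which satisfies the bound in (c), and let $t=\lceil1.1x+4\rceil$. Any $t$ specified further pairs are all present with probability at most $n^{-t}$. So $X$ spans at least $t$ such pairs with probability at most
\[
\Bigl(\frac{2D(X)^2}{xn}\Bigr)^t\le\bigl(2k^4(x/n)^{0.96}\bigr)^{1.1x+4}.
\]
Multiplying by $(en/x)^x$ gives $O((x/n)^{3.84}2^{-x})$, whose sum over $x$ is $O(n^{-3})$.
\end{proof}

From now on, assume the conclusions of Lemmas~\ref{edges} and~\ref{clusters}. Let $A\subseteq V(F)$ and $z\in A$. An edge $e$ of $F$ at $z$ is {\it $A$-linked} if it begins a walk from $z$ to a node of $A$ which has length at most $4$ and never uses the same edge twice in succession. We claim that
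\begin{equation}\label{eq:links}
\text{if $1\le|A|\le e^{-k}n/91$, there are fewer than $30|A|$ such pairs $(z,e)$.}
\end{equation}
Otherwise, choose $30|A|$ pairs and a walk for each. Together with $A$, the walks form a subgraph on $x\le91|A|$ nodes. Its degrees are at least $2$ outside $A$, and sum to at least $30|A|$ on $A$. So it has at least $x+14|A|\ge1.1x+4$ edges, contrary to (d).

Start with $A$ equal to the set $A_0$ of vertices counted in (a). While some high $z\notin A$ has at least $60$ edges that are $(A\cup\{z\})$-linked, add $z$ to $A$. By~\eqref{eq:links}, the size of $A$ never reaches $2|A_0|+1$, so $|A|\le2e^{-2k}n$. Applying (c) four times shows that the set $X$ of nodes within distance $3$ of $A$ in $F$ has $D(X)\le e^{-k}n/2$. Using~\eqref{eq:links} repeatedly, order $A$ as $z_1,z_2,\dots$ so that $z_i$ has fewer than $30$ edges that are $A_i$-linked, where $A_i=\{z_1,\dots,z_i\}$.

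To {\it fire} an edge $e$ at $z_i$ is to delete $e$ if its other end is high, and otherwise to delete the whole cluster at its other end. For $i=1,2,\dots$ in turn, fire edges of $F$ at $z_i$ which are not $A_i$-linked, until $z_i$ has degree $k$. At least $d(z_i)-1028\ge d(z_i)-k$ edges qualify.

We check that no degree falls below $k$. If firing $e$ at $z_i$ removes an edge $f$ from another high vertex $x$, then $F$ has a path of length at most $2$ from $z_i$ to $x$, starting with $e$ and ending with $f$. This has three consequences. First, any edge lost by $z_i$ before its turn is $A_i$-linked, so the qualifying edges are still present. Second, a firing at $z_i$ removes exactly one edge at $z_i$ and none at $z_1,\dots,z_{i-1}$. Third, no high vertex loses two edges through firings at other vertices, since joining the two paths would show that the later fired edge was linked. Thus all vertices of $A$ finish with degree $k$, and all other high vertices lose at most one edge. The surviving low vertices lose none.

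If the number of surviving vertices is odd, delete in addition one cluster $\{y\}$ at distance more than $3$ from $A$. It exists by (b), and its neighbours have lost no edges so far. Call the resulting graph $K'$. It has minimum degree at least $k$ and an even number of vertices, and it omits at most $e^{-k}n$ vertices of $K$. We finish by showing that $K'$ has a $k$-factor.

Let $W$ be the set of vertices of degree greater than $k$ in $K'$, and let $J=K'[W]$. Since $W\cap A=\emptyset$, the graph $J$ is an induced subgraph of $G_\tau$. For $z\in W$, let $a(z)$ be $k$ minus its number of neighbours in $K'-W$, and let $b(z)=d_{K'}(z)-k\ge1$. Then $a(W)$ is even, and an $a$-factor of $J$ extends to a $k$-factor of $K'$ by adding all edges of $K'$ outside $J$.

A vertex $z\in W$ has fewer than $k/4$ low neighbours. If $x$ is a high neighbour of $z$ in $K'-W$, then either $zx$ is $(A\cup\{z\})$-linked or $x$ is adjacent to $y$. There are fewer than $60$ neighbours of the first kind, and at most $6$ of the second by (d). Hence $k/2\le a(z)\le k$. Moreover, at most $2n/k$ vertices of $K'$ lie outside $W$, and $\pi(\la)=\la/c=1-o_k(1)\xi/k$. Therefore
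\[
a(S)\ge k|S|-2n\quad\text{for all }S\subseteq W,\qquad |W|=(1-o_k(1)\xi/k)n.
\]
Suppose that $J$ has no $a$-factor, and take $S,T,X$ as in Lemma~\ref{barrier}. Write $|S|=sn$ and $|T|=tn$.

\medskip\noindent{\bf Case 1\ } $s+t\ge\eta/2$.

\smallskip
By Lemma~\ref{edges}(i), $e(S,T)\le cstn+4\sqrt k\,n$ and
\[
b(T)\ge2e(T)+e(T,W\setminus T)-k|T|\ge(c-k)tn-o_k(1)\xi n.
\]
Also $q(S,T)\le n$. Since $s+t\le1$ and $k\ge c-k$,
\[
\delta(S,T)/n\ge ks(1-t)+(c-k)t(1-s)-o_k(1)\xi\ge(c-k)(s^2+t^2)-o_k(1)\xi .
\]
This is positive for large $k$, a contradiction.

\medskip\noindent{\bf Case 2\ } $s+t<\eta/2$.

\smallskip
By Lemma~\ref{barrier}(i), the sets $U=S\cup X$ and $T$ satisfy the degree conditions in Lemma~\ref{edges}(ii), and $U\ne\emptyset$. So $|X|>\eta n/2$. Lemma~\ref{barrier}(iii) now gives two sets of at least $\eta n/4$ vertices with no edges between them. For large $k$, this contradicts Lemma~\ref{edges}(i). \qed

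\section{Proof of Lemma~\ref{ode}}\label{sec:ode}

Put $j=k-1$, $y=\la-v$, $w=v-u$ and
\[
\Gamma(u)=\int_0^ug(x)\,dx=c\sum_{i\ge k}p_i(u).
\]
We have $\Gamma(\la)=\la-g(\la)$ and $g(\la)=\la/R(\la)<\la/j$. In particular $0<\psi(0,\la)<1$. If $g\le M$ on $[v,\la]$, then
\begin{equation}\label{eq:lower}
w\psi=j\int_u^vg(x)\,dx-(j-1)w>(j-1)u-j\Gamma(u)-(jM-j+1)y .
\end{equation}

In each case below we choose a function $h$ with $h(u)^2\ge Mg(u)$ which eventually reaches $1$, and show that $\psi>h$ along the solution until $\psi=1$. This proves the lemma. The argument is by continuity. As long as $\psi\ge h$ we have $y\le\int_0^ug/h$, and we check that this bound implies $\psi>h$. Strict bounds on $c_k$ and $\la_k$ also hold for $c$ and $\la$ when $c$ is close to $c_k$.

\medskip\noindent{\bf Case 1\ } $k\ge5$.

\smallskip
We claim that $\la\le\Lambda j$, that $g(u)\le\gamma u^2$ on $[0,2]$, and that $g\le M$ on $[\la-4\gamma,\la]$, where
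\[
(\Lambda,\gamma,M)=(1.225,\,0.154,\,1.33)\ \text{ for }k=5,\qquad (\Lambda,\gamma,M)=(1.5,\,0.076,\,1.7)\ \text{ for }k\ge6.
\]
On $[0,2]$ we have $g(u)/u^2\le c\,2^{j-2}e^{-2}/j!$. For $k=5$, evaluating $R$ and $x/\pi(x)$ at $4.9$ gives $\la_5<4.9$ and $c_5<6.8$. The claims follow, using $g\le g(4)$.

For $k\ge6$, the first $j$ terms of the series for $R(3j/2)$ are at least $1$, by the inequality of arithmetic and geometric means. So $\la_k<3j/2$. Since $\pi(3j/2)>\pi(j)\ge1/2$, we get $c_k<3j$, which gives the value of $\gamma$ for $k\ge7$. For $k=6$ use $c_6\le6.3/\pi(6.3)<8.4$ instead. Finally, $(\log g)'\ge-1/3$ on $(0,\la]$ and $g(\la)<1.5$, so $g\le1.5e^{4\gamma/3}<1.7$ on $[\la-4\gamma,\la]$.

Take $h(u)=u/2$ on $[0,2]$, noting that $M\gamma<1/4$. Then $y\le\gamma u^2$ and $\Gamma(u)\le\gamma u^3/3$. Comparing $R(\la)>4$ with a geometric series shows that $\la>3k/4$, so $w>0$. By~\eqref{eq:lower} and $w\le\Lambda j-u$, we have $\psi>u/2$ provided that
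\[
1-\frac\Lambda2-(M-1)\gamma u-\frac{\gamma u^2}3-\frac{1+\gamma u-u/2}{j}\ge0 .
\]
The left side is concave in $u$ and increasing in $j$. It is positive at $u=0$ and at $u=2$, both for $j=4$ with the first set of constants and for $j=5$ with the second. This completes the case.

\medskip\noindent{\bf Case 2\ } $k=4$.

\smallskip
Here $g(x)=cx^3e^{-x}/6$, with $3.383<\la<3.384$ and $5.149<c<5.15$. We can take $M=1.154>g(3)$, and~\eqref{eq:lower} becomes
\[
w\psi>2u-3\Gamma(u)-1.462\,y .
\]
We treat three intervals in turn. All the numerical values below come from evaluating Poisson tail probabilities.

On $[0,0.5]$ we have $g(u)\le0.261u^2$, and we take $h(u)=0.59u$. Then $h^2\ge Mg$ and $y\le0.222u^2$, so
\[
w(\psi-h)>2u-0.261u^3-0.325u^2-0.59u(3.384-u)\ge u(0.003+0.265u-0.261u^2)\ge0 .
\]

On $[0.5,1.3]$ take $h(u)=\theta u$ with $\theta=0.615$. Since $g(u)\le0.316u^2$, again $h^2\ge Mg$. Let $Y(u)=\int_0^ug/h$. From $\int_0^ug(x)x^{-1}dx=(c/3)\sum_{i\ge3}p_i(u)$ we obtain $Y(0.5)<0.0419$ and $Y(1.3)<0.4006$. If $y\le Y(u)$, then
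\[
w(\psi-h)>\Phi(u):=2u-3\Gamma(u)-1.462\,Y(u)-\theta u\bigl(3.384-u-Y(u)\bigr).
\]
As $\Gamma(0.5)<0.0091$ and $\Gamma(1.3)<0.2220$, we have $\Phi(0.5)>0.03$ and $\Phi(1.3)>0.002$. With $\kappa=1.462/\theta$,
\[
\Phi''(u)=2\theta-\frac c6\,ue^{-u}\bigl(2\kappa+(5-\kappa)u-2u^2\bigr)\le1.23-0.858\cdot0.303\cdot4.78<0
\]
on this interval. Hence $\Phi>0$ throughout it. If $\psi$ has not yet reached $1$, the solution arrives at $u=1.3$ with $v>2.982$.

On $[1.3,1.82]$ put $t=u-1.3$, and take
\[
h(u)=0.805+0.38t,\qquad V(u)=2.982-0.66t-0.195t^2 .
\]
The function $g$ is concave on $[3-\sqrt3,3+\sqrt3]$, and its tangent at $1.5$ gives $g(u)\le0.5176+0.647t$. Therefore
\[
h^2-Mg\ge0.05-0.135t+0.1444t^2>0,\qquad |V'|h-g\ge0.0137-0.08225t+0.1482t^2>0,
\]
since both quadratics have negative discriminant.

For $1.3\le u<v\le3$, the mean $\int_0^1g(u+x(v-u))\,dx$ is concave in $(u,v)$ and increasing in $v$. As $V$ is concave, so is $\psi(u,V(u))$. At the endpoints,
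\[
\psi(1.3,2.982)>0.806>h(1.3),\qquad \psi(1.82,2.586072)>1.004>h(1.82)=1.0026 .
\]
So $\psi(u,V(u))>h(u)$ on the whole interval. Next, $g>1$ on $[2.5,\la]$. It follows that if $V(u)\le v\le\la$ and $\psi(u,v)\le1$, then $\psi(u,v)\ge\psi(u,V(u))>h(u)$. At such a point the solution has $|dv/du|<g/h<|V'|$, so it cannot cross below $V$. Thus $\psi>h$ until $\psi=1$. Since $h(1.82)>1$, this value is reached before $u=1.82$. \qed

\end{document}
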